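\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{setup}[lem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\corrdeg}{\operatorname{corr.deg}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}

\title{Correspondences of bounded degree on $K3$ surfaces}
\author{Claude}
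\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a $K3$ surface of Picard rank one and large degree. We prove that every correspondence of bounded degree between $S$ and an arbitrary surface $Y$ is the graph of a rational map $Y\dashrightarrow S$. In particular, the correspondence degree of two very general polarized $K3$ surfaces tends to infinity with the degree of either polarization.
\end{abstract}

\maketitle

\section{Introduction}

Any two complex projective surfaces $X$ and $Y$ are joined by a correspondence, that is, by an irreducible surface $Z\subset X\times Y$ which dominates both factors. Lazarsfeld and Martin \cite{LM} proposed to compare $X$ and $Y$ by asking how simple $Z$ can be. Their basic invariant is the correspondence degree
\[
\corrdeg(X,Y)=\min_Z\bigl\{\deg(Z\to X)\cdot\deg(Z\to Y)\bigr\},
\]
whose logarithm is a metric on birational classes. It is related to the degree of irrationality by
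\begin{equation}\label{eq:upper}
\corrdeg(X,Y)\le \irr(X)\cdot\irr(Y).
\end{equation}
For very general hypersurfaces of large degree they computed it in \cite{LM}, and they treated self-correspondences in \cite{LM2}. Both results rest on the positivity of the canonical bundle.

For $K$-trivial surfaces this tool is missing, and the measures of association that have been determined do not depend on the polarization. The least genus of a family of curves covering a correspondence is $1$ for two $K3$ surfaces \cite{LM}. Moretti and Passeri \cite{MP} showed that it is $3$ for a very general $K3$ surface and a very general abelian surface, and $6$ for two very general abelian surfaces. The correspondence degree of two very general abelian surfaces is at most $16$, by \eqref{eq:upper} and \cite{Chen}.

The purpose of this paper is to show that the correspondence degree of $K3$ surfaces is unbounded. More precisely, we describe all correspondences of bounded degree that involve a $K3$ surface of large degree. For a projective $K3$ surface $S$ put
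\[
\mu(S)=\min\{\,C^2 \mid 0\ne C\in\Pic(S),\ C^2\ge0\,\}.
\]
Thus $\mu(S)=2d$ if $\Pic(S)$ is generated by a polarization of degree $2d$. Our first result concerns covers of $S$.

\begin{thmIntr}\label{thm:covers}
Fix $k,h\ge1$, and let $S$ be a projective $K3$ surface with $\mu(S)$ sufficiently large in terms of $k$ and $h$. Let $Z\dashrightarrow S$ be a generically finite dominant map of degree at most $k$. Then $Z$ has no rational fibration in curves of geometric genus at most $h$. Unless the map is birational, $Z$ is of general type and $\vol(Z)>h$.
\end{thmIntr}

So a one-parameter family of curves of small genus covering $S$, such as those used in \cite{LM,MP}, must pass through a general point many times. The main theorem is the following.

\begin{thmIntr}\label{thm:main}
Fix $k\ge1$, and let $S$ be a projective $K3$ surface with $\mu(S)$ sufficiently large in terms of $k$. Let $Y$ be any projective surface, and let $Z\subset S\times Y$ be a correspondence with
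\[
\deg(Z\to S)\cdot\deg(Z\to Y)\le k.
\]
Then $Z$ is the graph of a rational map $Y\dashrightarrow S$.
\end{thmIntr}

No genericity is assumed, and the condition that $\mu(S)$ be large is necessary (Example~\ref{ex:sharp}).

\begin{corIntr}\label{cor:main}
For every $k$ there is $d_k$ such that every $K3$ surface $S$ of Picard rank one and degree $2d\ge 2d_k$ has the following properties.
\begin{enumerate}
\item $\corrdeg(S,Y)>k$ for every surface $Y$ that is neither birational to $S$ nor of general type.
\item The diagonal is the only self-correspondence of $S$ whose two degrees have product at most $k$.
\end{enumerate}
In particular, for very general polarized $K3$ surfaces $S_1,S_2$ of degrees $2d_1,2d_2$,
\[
\corrdeg(S_1,S_2)\longrightarrow\infty\qquad\text{as}\qquad \max(d_1,d_2)\longrightarrow\infty .
\]
\end{corIntr}

The special case of Theorem~\ref{thm:main} in which $Y=\mathbb P^2$ and $Z\to S$ is birational says that $\irr(S)$ tends to infinity with $d$, as conjectured in \cite[Conjecture~4.2]{BDELU}. Lower bounds for $\irr$ give no information on $\corrdeg$ through \eqref{eq:upper}, and here neither projection is assumed to be birational. The closest earlier results concern $S$ alone. Ein and Lazarsfeld \cite{EL20} showed that the least genus of a pencil on $S$ grows like $\sqrt d$, and their lower bound is the starting point of our argument. Bai \cite{Bai} compared this genus with $\irr(S)$ and with the fibering gonality. Maps of small degree are studied in \cite{Mor,BCCD}. Stapleton \cite{Sta} proved that $\irr(S)=O(\sqrt d)$, so that $\corrdeg(S_1,S_2)=O(\sqrt{d_1d_2})$. Our proof is by contradiction and gives no rate of growth.

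Both theorems follow from a substitute for the Castelnuovo--Severi inequality, Proposition~\ref{prop:key}. Let $X$ be a surface of large volume $V$, and let $p_1,p_2:X\dashrightarrow W$ be two maps of bounded degree that differ by an automorphism of $X$. Suppose that the invariants of $W$ are negligible compared with $V$, and let $D$ be the divisor along which $p_1=p_2$. On a suitable blow-up of $W$, with canonical class $K$, the Lefschetz formula shows that $D^2+K\cdot D$ is negligible. If $K\cdot D$ were of order $V$, we could construct too many bicanonical forms on $W$ by reduction to positive characteristic. Hence $D$ is nearly isotropic and nearly orthogonal to $p_1^*K$ and $p_2^*K$. When $D$ is not itself negligible, the Hodge index theorem makes these classes nearly proportional. It follows that the image of $X$ in $W\times W$ has negligible volume. This allows us to replace a self-correspondence of $S$ by one of smaller degree.

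Several ideas are borrowed. The use of the Hodge index theorem on components of the preimage of a branch curve goes back to Nori \cite{Nori} and Kulikov \cite{Kul}. Playing traces of forms against separation of points is the method of \cite{BDELU,LM}. The passage from Seshadri constants to adjoint sections through the trace of Frobenius follows Musta\c{t}\u{a} and Schwede \cite{MS}.

\section{Divisor classes on covers of a $K3$ surface}

We first explain why $\mu(S)$ is the right invariant.

\begin{ex}\label{ex:sharp}
Every projective $K3$ surface $S$ has a dominant rational map to a surface, of degree between $2$ and $4\max(1,\mu(S))$. If $\mu(S)=0$, then $S$ has a genus one fibration, and $x\mapsto\cO(2x)$ defines a map of degree $4$ to the relative $\Pic^2$. If $\mu(S)>0$, then there is a nef class $L$ with $L^2=\mu(S)$, and a general net in $|2L|$ gives a map of degree $4\mu(S)$ to $\mathbb P^2$. The graph of such a map violates the conclusion of Theorem~\ref{thm:main}.
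\end{ex}

\subsection{Conventions}
We identify a surface with its function field, and write $W\subset X$ for a finite extension. Models are smooth and projective. Standard facts on surfaces and on $K3$ surfaces can be found in \cite{BHPV,Huy}.

Let $\cN(X)$ be the direct limit of the spaces $\NS(X')_{\mathbb R}$ over all models $X'$ of $X$ (see \cite{BFJ}). If $W\subset X$, then pull-back embeds $\cN(W)$ in $\cN(X)$ and multiplies intersection numbers by $[X:W]$. If the extension is Galois, then $\cN(W)$ is the space of invariant classes. In general, averaging in a Galois closure gives the orthogonal projection $\cN(X)\to\cN(W)$, which therefore preserves nef and big classes. For nef classes $x,y,z$, the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
x^2\,y^2\le(x\cdot y)^2,\qquad (x\cdot y)\,z^2\le2\,(x\cdot z)(y\cdot z).
\end{equation}
The same inequalities hold for nef classes in $H^{1,1}(X',\mathbb R)$.

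If $\kappa(X)\ge0$, let $P_X\in\cN(X)$ be the canonical class of the minimal model, so that $\vol(X)=P_X^2$. Pluricanonical forms pull back, so for $W\subset X$ with $\kappa(W)\ge0$ the class $P_X-P_W$ is pseudoeffective. Hence
\begin{equation}\label{eq:mono}
P_W\cdot x\le P_X\cdot x\quad\text{for nef }x\in\cN(X),\qquad \vol(W)\le\vol(X).
\end{equation}

If one of the theorems failed, there would be a sequence of counterexamples with $\mu\to\infty$. We therefore work throughout in the following situation.

\begin{setup}\label{setup:seq}
Fix a sequence of projective $K3$ surfaces $S=S_\nu$ with $\mu(S_\nu)\to\infty$. To avoid passing repeatedly to subsequences, fix a non-principal ultrafilter on the indices. All objects may depend on $\nu$, which is omitted from the notation. Statements are meant for almost all $\nu$, and limits are taken along the ultrafilter. The symbols $O$ and $o$ and the word \emph{bounded} are understood in this sense. For positive quantities, $a\asymp b$ means $a=O(b)$ and $b=O(a)$; note that either $a=o(b)$ or $b=O(a)$.

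\emph{All finite extensions below have bounded degree.} Their degrees, Galois groups and lattices of intermediate fields may thus be regarded as independent of $\nu$. The order of magnitude of an intersection number does not depend on the field in which it is computed.

We call a surface \emph{fibred} if it has a rational map onto a curve whose general fibre is irreducible of bounded geometric genus.
\end{setup}

The following lemma contains all that we use about $\mu(S)$. Its first part is the argument of \cite{EL20}.

\begin{lem}\label{lem:K3}\leavevmode
\begin{enumerate}
\item $S$ is not fibred.
\item If $S\subset W$ and $\kappa(W)=0$, then $W$ is a $K3$ surface with no non-trivial symplectic automorphism of finite order.
\item $S$ has no non-trivial automorphism of bounded order.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $C$ move in a pencil of curves of geometric genus $h$, with multiplicities $m_i$ at the base points, infinitely near ones included. Then $C^2=\sum m_i^2$ and $\sum m_i=2h-2$. Hence $\mu(S)\le(2h-2)^2$.

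(2) An indefinite lattice of rank at least $5$ represents zero, so $\rho(S)\le4$. The transcendental lattice of $W$ therefore has rank at least $18$, and $W$ is a $K3$ surface with $\rho(W)\le4$. By Nikulin's theorem, a non-trivial symplectic automorphism of finite order forces $\rho\ge8$ \cite[Chapter~15, \S1]{Huy}.

(3) Such an automorphism, say of order $n$, is not symplectic by (2). Its invariant lattice in $H^2(S,\mathbb Z)$ is then contained in $\Pic(S)$. This lattice contains an ample class, and its discriminant divides $n^{22}$. There are finitely many lattices of bounded rank and discriminant, so $\mu(S)$ would be bounded.
\end{proof}

\subsection{Fibrations of bounded genus}

\begin{lem}\label{lem:fib}\leavevmode
\begin{enumerate}
\item Suppose that $\vol(X)\to\infty$. Let $C\in\cN(X)$ be the class of a fibre of a rational map onto a curve, with $P_X\cdot C=O(1)$. Then $X$ has a fibration of bounded genus that is preserved by all automorphisms of $X$.
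\item Let $Y\subset X$ be Galois, with $\kappa(X)\ge1$ and $Y$ not fibred. Then $\vol(X)\to\infty$ and $X$ is not fibred.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $C_0$ be the image, in the minimal model, of a component of a general fibre. It is nef, and $P_X\cdot C_0=O(1)$. For any automorphism $g$,
\[
(C_0+gC_0)^2\le 4(P_X\cdot C_0)^2/\vol(X)<1 .
\]
Thus $C_0^2=C_0\cdot gC_0=0$. The curves $C_0$ are the fibres of an invariant fibration, and their genus is bounded by adjunction.

(2) Let $G$ be the Galois group. A $G$-invariant fibration of $X$ induces a fibration of $Y$ of no larger genus. So $X$ has no invariant fibration of bounded genus. In particular $\kappa(X)=2$.

Take a non-constant ratio $f$ of two $5$-canonical forms. Some elementary symmetric function of the conjugates of $f$ is non-constant, and it is a ratio of two $m$-canonical forms with $m=5|G|$. It defines an invariant fibration. On the minimal model its fibres satisfy $P_X\cdot C_0\le m\vol(X)$ and $C_0^2\le m^2\vol(X)$. Hence $\vol(X)\to\infty$.

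Finally, the fibre class of a fibration of genus $h$ satisfies $P_X\cdot C\le2h-2$. So $X$ is not fibred, by (1).
\end{proof}

\subsection{Coincidence divisors}
Let $\iota_1\ne\iota_2$ be embeddings of $W$ in $X$, and let $W'$ be a model of $W$. On a suitable model $X'$ they are given by morphisms $p_1,p_2:X'\to W'$ for which the preimage of the diagonal under $(p_1,p_2)$ is an effective Cartier divisor. We call it the \emph{coincidence divisor} $D_{W'}(\iota_1,\iota_2)$. It is compatible with pull-back, so it has a class in $\cN(X)$. It can only decrease when $W'$ is blown up.

Suppose that $X$ is Galois over a subfield, and that a divisorial valuation $v$ of $X$ is ramified over it. The inertia group of $v$ is non-trivial and acts trivially on the residue field. Therefore
\begin{equation}\label{eq:inertia}
v\bigl(D_{W'}(\iota,\gamma\iota)\bigr)\ge1\qquad\text{whenever $\gamma$ is in the inertia group and $\gamma\iota\ne\iota$.}
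\end{equation}

We call a collection of embeddings of $W$ \emph{admissible} in either of two cases. The first is that $W$ has no genus one fibration. The second is that the embeddings agree on a subfield $Y\subset W$ such that $W=YT$ whenever $T\subset W$ is the function field of the base of a genus one fibration. Distinct members of an admissible collection differ on every such $T$.

\begin{lem}\label{lem:A}
Suppose that $\kappa(W)\ge1$ or that $W$ is a $K3$ surface. In the latter case let $x$ be a nef real class with $x^2=1$ on the minimal model $W_0$. There is a nef real class $A$ on $W_0$ such that:
\begin{enumerate}
\item $A=P_W$ if $\kappa(W)\ge1$, while $A^2\le1$ and $A\cdot x\le2$ in the $K3$ case;
\item for every admissible pair $\iota_1\ne\iota_2$ and every model $W'$, the class
\[
c\,(\iota_1A+\iota_2A)-D_{W'}(\iota_1,\iota_2)
\]
is pseudoeffective, where $c$ is an absolute constant.
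\end{enumerate}
\end{lem}

\begin{proof}
We may take $W'=W_0$. Let $s,s'$ be sections of a line bundle $L$ on $W_0$ such that $\iota_1$ and $\iota_2$ differ on $s/s'$. Then $p_1^*s\,p_2^*s'-p_1^*s'\,p_2^*s$ is a non-zero section of $p_1^*L\otimes p_2^*L$ that vanishes on the coincidence divisor. This settles the case $\kappa(W)\ge1$, because for an absolute constant $m$ the system $|mK_{W_0}|$ defines the Iitaka fibration (Bombieri \cite[Chapter~VII]{BHPV} and Iitaka \cite{Iit}).

Let $W_0$ be a $K3$ surface. Suppose first that some non-zero $a\in\Pic(W_0)$ has $a^2=0$ and $0<a\cdot x\le1$. Reflecting $a$ in a $(-2)$-curve on which it is negative does not increase $a\cdot x$. So we may assume that $a$ is nef. It is then a multiple of the fibre class $A$ of a genus one fibration, and the previous argument applies to the pencil $|A|$.

Suppose now that there is no such $a$. Consider the Euclidean norm given by $|a|_x^2=2(a\cdot x)^2-a^2$, which satisfies $|a|_x^2\ge|a^2|$. All non-zero integral classes have norm at least $\sqrt2$. As $\rho\le20$, the number of those with norm at most $8$ is bounded by an absolute constant. Hence there are an absolute constant $0<c_0\le1$ and a real class $y$, with $y^2=1$ and $0<y\cdot x\le2$, such that $|y\cdot a|\ge c_0$ for all of them.

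We have $|\cdot|_x\le4|\cdot|_y$. So a class with $a^2\in\{0,-2\}$ and $|y\cdot a|<1$ has $|a|_x\le8$. Thus $|y\cdot a|\ge c_0$ for every non-zero integral $a$ with $a^2\in\{0,-2\}$. For $a^2>0$ we have $|y\cdot a|\ge\sqrt{a^2}$. Reflect $y$ as above into a nef class $A$. Then $A^2=1$, $A\cdot x\le2$, and for an absolute constant $0<c_1\le1$,
\begin{equation}\label{eq:walls}
|A\cdot a|\ge c_1\sqrt{a^2+3}\qquad\text{for all }0\ne a\in\Pic(W_0)\text{ with }a^2\ge-2 .
\end{equation}

We claim that $A-\frac{c_1}2\delta$ is nef on the Hilbert square $W_0^{[2]}$, where $2\delta$ is the exceptional divisor. Use the Beauville--Bogomolov form, for which $\delta^2=-2$, to identify curve classes with rational divisor classes. By \cite[\S12]{BM} (see also \cite{BHT}), the Mori cone is generated by the closed positive cone and by classes
\[
R=a+\beta\delta,\qquad a\in\Pic(W_0),\quad \beta\in\tfrac12\mathbb Z,\quad a^2-2\beta^2\ge-\tfrac52 .
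\]
Our class lies in the positive cone, so it suffices to test it on these $R$. Its degree on $R$ is $A\cdot a+c_1\beta$, and $A\cdot a\ge0$ because $A$ is nef. If $a\ne0$, then $|\beta|\le\sqrt{a^2+3}$ and \eqref{eq:walls} applies. If $a=0$, then $R$ is contracted by the Hilbert--Chow morphism, for which $-\delta$ is relatively ample. This proves the claim.

The map $(p_1,p_2)$ lifts to the blow-up of the diagonal. So it induces a morphism $X'\to W_0^{[2]}$ under which $\delta$ pulls back to the coincidence divisor. This gives (2).
\end{proof}

\begin{lem}\label{lem:comp}
Let $W$ and $A$ be as in Lemma~\ref{lem:A}, and let $W\subset X$. Suppose that $X$ is generated by the images of a bounded admissible collection of embeddings $\iota_j$ of $W$, one of which is the inclusion. Then
\[
P_X\cdot A=O\Bigl(P_W\cdot A+\sum_j\iota_jA\cdot A\Bigr).
\]
\end{lem}

\begin{proof}
Replace $X$ by its Galois closure over $W$, with group $\Gamma$, and the collection by $\{\gamma\iota_j\}_{\gamma\in\Gamma}$. This is harmless, by \eqref{eq:mono} and because $\Gamma$ fixes $A$. Let $\pi:X'\to W_0$ be a morphism from a model of $X$, and write $K_{X'}=\pi^*K_{W_0}+R$.

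Components of $R$ contracted by $\pi$ have degree zero on $A$. Any other component is ramified and has coefficient less than $|\Gamma|$. Since the $\iota_j(W)$ generate $X$, such a component is contained in some $D_{W_0}(\iota_i,\iota_j)$, by \eqref{eq:inertia}. Hence
\[
P_X\cdot A\le K_{X'}\cdot A\le P_W\cdot A+|\Gamma|\sum_{\iota_i\ne\iota_j}D_{W_0}(\iota_i,\iota_j)\cdot A .
\]
Now apply Lemma~\ref{lem:A}(2).
\end{proof}

\section{Conjugate maps to a surface of small volume}

This section contains the main estimate, Proposition~\ref{prop:key}. We begin with two results on separation of points.

\subsection{Seshadri constants and bicanonical forms}

\begin{lem}\label{lem:sesh}
Suppose that $X$ is not fibred and that $V=\vol(X)\to\infty$. Let $r=o(V)$, and let $c>0$ be a constant. Then $P_X-c\sum_{j=1}^rE_j$ is nef on the blow-up of the minimal model at $r$ very general points.
\end{lem}

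\begin{proof}
Otherwise there is an irreducible curve $C$, with multiplicities $m_j$ at the points, such that $P_X\cdot C<cs$, where $s=\sum m_j$. The points are very general, so $C$ moves with them. By \cite[Corollary~1.2]{EL93}, a curve moving in a non-trivial family of irreducible curves with a point of multiplicity at least $m$ has self-intersection at least $m(m-1)$. Let $m_i$ be the least non-zero multiplicity. Applying this fact on the blow-up at the other points, we get
\[
C^2\ge\sum_jm_j^2-m_i .
\]
If $s\ge2$, then $C^2\ge\frac12\sum m_j^2\ge s^2/2r$. By \eqref{eq:hodge} this gives $V<2rc^2$, which is false. If $s=1$, then $0\le C^2<c^2/V$, so $C^2=0$. Then $C$ is a fibre of a fibration, whose genus is bounded because $P_X\cdot C<c$. This is also excluded.
\end{proof}

The next statement concerns a single pair of maps and involves no asymptotics. Let $p_1\ne p_2:X'\to W'$ be surjective morphisms of smooth projective surfaces whose coincidence scheme is a Cartier divisor $D$. Put $K_i=p_i^*K_{W'}$. Let $U\subset(W')^r$ be the dense open set of tuples $w=(w_j)$ such that both maps are finite and \'etale over each $w_j$, and such that the $2r$ fibres $p_i^{-1}(w_j)$ are pairwise disjoint. Let $\Sigma_w$ be the union of these fibres. It is disjoint from $D$.

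\begin{prop}\label{prop:frob}
Suppose that there is a nef $\mathbb Q$-divisor $B$ on $X'$ such that
\begin{enumerate}
\item $(K_1+D-B)^2+(K_2-B)^2>0$;
\item $(K_i-B)\cdot B>0$ for $i=1,2$;
\item for some $w\in U$, the class $B-3\sum_{x\in\Sigma_w}E_x$ is nef on the blow-up of $\Sigma_w$.
\end{enumerate}
Then $h^0(W',2K_{W'})\ge r$.
\end{prop}

\begin{proof}
Add a small ample class to $B$. Then (1) and (2) still hold, and both $B$ and $B-2\sum E_x$ are ample. Spread out the data over a finitely generated ring, and pass to a geometric fibre over a general closed point. This preserves intersection numbers, ampleness, the conditions on $D$ and $w$, and the number $h^0(2K_{W'})$. We may thus work over an algebraically closed field of characteristic $\ell>0$, with $\ell$ prime to the denominators of $B$.

\emph{Step 1: a trace map.} Let $\overline X\subset X'\times W'$ be the union of the graphs of $p_1$ and $p_2$, with projections $\pi$ to $X'$ and $p$ to $W'$. The graphs meet along $D$, so $\pi_*\cO_{\overline X}$ is an extension of $\cO_{X'}$ by $\cO_{X'}(-D)$. Hence $\pi$ is finite and flat, and $\overline X$ is Cohen--Macaulay. The rank two bundle $\cE=(\pi_*p^*\omega_{W'}^{-1})^\vee$ sits in an exact sequence
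\begin{equation}\label{eq:E}
0\longrightarrow\cO(K_2)\longrightarrow\cE\longrightarrow\cO(K_1+D)\longrightarrow0,
\end{equation}
and away from $D$ it equals $\cO(K_1)\oplus\cO(K_2)$. Duality for $\pi$ gives $\omega_{X'}\otimes\cE=\pi_*(\omega_{\overline X}\otimes p^*\omega_{W'})$. The Grothendieck trace $p_*\omega_{\overline X}\to\omega_{W'}$ therefore induces a map
\[
\tau:H^0(X',\omega_{X'}\otimes\cE)\longrightarrow H^0(W',2K_{W'}).
\]
Write $s=(s_1,s_2)$ away from $D$. For $w\in U$ we have
\begin{equation}\label{eq:trace}
\tau(s)(w_j)=\sum_{p_1(x)=w_j}s_1(x)+\sum_{p_2(x)=w_j}s_2(x).
\end{equation}

\emph{Step 2: a section of a Frobenius pull-back.} Let $q=\ell^e$ be large and such that $L=(q-1)B$ is integral. Let $F$ be the $e$-th power of the absolute Frobenius of $X'$. By \eqref{eq:E}, the bundle $F^*\cE(-L)$ is an extension of $\cO(qK_1+qD-L)$ by $\cO(qK_2-L)$. Both line bundles have $H^2=0$, by (2) and Serre duality. By (1),
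\[
\chi\bigl(F^*\cE(-L)\bigr)=\tfrac12q^2\bigl((K_1+D-B)^2+(K_2-B)^2\bigr)+O(q)
\]
is positive as $q\to\infty$. So there is a non-zero section $u$ of $F^*\cE(-L)$. Write $u=(u_1,u_2)$ away from $D$, and fix $i$ with $u_i\ne0$.

By Serre vanishing on the blow-up, for large $q$ we also have
\[
H^1\Bigl(X',\ \omega_{X'}(L)\otimes\prod_{x\in\Sigma_w}\mathfrak m_x^{2q-1}\Bigr)=0 .
\]
Fix such a $q$. The vanishing is an open condition on $w\in U$. After moving $w$, we may therefore assume in addition that $u_i$ vanishes nowhere on $\Sigma_w$. Since $\mathfrak m_x^{2q-1}$ is contained in the Frobenius power $\mathfrak m_x^{[q]}$, global sections of $\omega_{X'}(L)$ can be prescribed modulo $\mathfrak m_x^{[q]}$ at all $x\in\Sigma_w$ simultaneously.

\emph{Step 3: independent forms.} The trace of Frobenius $F_*\omega_{X'}\to\omega_{X'}$ is surjective. Tensoring it with $\cE$ gives a map
\[
\Phi:F_*(\omega_{X'}\otimes F^*\cE)\longrightarrow\omega_{X'}\otimes\cE .
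\]
It respects the decomposition of $\cE$ away from $D$, and it sends sections that vanish modulo $\mathfrak m_x^{[q]}$ to sections that vanish at $x$.

Fix $j$ and a point $x\in p_i^{-1}(w_j)$. Since $u_i$ is a local generator at $x$, we can choose $\eta\in H^0(\omega_{X'}(L))$ so that $s=\Phi(\eta u)$ has $s_i(x)\ne0$ and vanishes at all other points of $\Sigma_w$. By \eqref{eq:trace}, the form $\tau(s)$ is non-zero at $w_j$ and vanishes at $w_{j'}$ for $j'\ne j$. As $j$ varies we obtain $r$ independent bicanonical forms.
\end{proof}

\subsection{The main estimate}
We keep the following notation for the rest of the section.

\begin{setup}\label{setup:key}
Let $X$ be a surface that is not fibred, with $V=\vol(X)\to\infty$, and put $P=P_X$. Let $W,Y\subset X$ be subfields, each containing a copy of $S$. Assume that:
\begin{enumerate}
\item[(a)] $\vol(W)=o(V)$ and $\vol(Y)=o(V)$;
\item[(b)] $X$ is the Galois closure of $WY$ over $Y$, and the embeddings $g|_W$, for $g\in G=\Gal(X/Y)$, are admissible;
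\item[(c)] the orthogonal projection $Q$ of $P$ to $\cN(W)$ satisfies $Q^2=O(V)$.
\end{enumerate}
Let $H=\Gal(X/WY)$ be the subgroup of $G$ acting trivially on $W$.
\end{setup}

\begin{prop}\label{prop:key}
There is a subgroup $G'$, with $H\subsetneq G'\subset G$, such that the compositum of the fields $gW$, $g\in G'$, has volume $o(V)$.
\end{prop}

We use the $G$-invariant Euclidean norm on $\cN(X)$ defined by
\[
\|x\|^2=2(x\cdot P)^2/V-x^2 .
\]
It satisfies $|x\cdot y|\le\|x\|\,\|y\|$. Call a class $x$ \emph{null} if $x\cdot P>0$, $x\cdot P\asymp V$ and $x^2=o(V)$. In that case put $\hat x=Vx/(x\cdot P)$. For null classes $x$ and $y$ we have
\begin{equation}\label{eq:null}
\|\hat x-\hat y\|^2=2\,\hat x\cdot\hat y+o(V).
\end{equation}
So the condition $x\cdot y=o(V)$ is an equivalence relation on null classes. We denote it by $x\parallel y$.

The first step is to choose a model of $W$. It must approximate $Q$ well, and yet have small Betti numbers.

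\begin{lem}\label{lem:model}
There are a model $W'$ of $W$, a real number $t\ge1$, and a class $A$ as in Lemma~\ref{lem:A} with the following properties. Put $K=K_{W'}$, and let $M$ be the push-forward of $Q$ to $W'$.
\begin{enumerate}
\item The numbers $b_2(W')$, $t(1+b_1(W'))$ and $h^0(2K)$ are $o(V)$, and $M^2=O(tV)$.
\item The numbers $K^2$, $A^2$ and $A\cdot K$ are $o(V)$.
\item $0\le K\cdot P=O(V)$, and $A\cdot P\le O(K\cdot P)+o(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ be the sum of $h^0(2K_{W_0})$ and the Betti numbers of the minimal model $W_0$. We claim that $b=o(V)$. If $\kappa(W)=0$, then $W_0$ is a $K3$ surface by Lemma~\ref{lem:K3}. If $\kappa(W)=2$, then $b=O(\vol(W))$, by Noether's formula, Noether's inequality and $\chi(\cO_W)>0$.

If $\kappa(W)=1$, let $C$ be the fibre class of the elliptic fibration and $\gamma$ the genus of its base. Then $P_W=\lambda C$ with $\lambda\ge\chi(\cO_W)+2\gamma-2$. We have $\lambda\,C\cdot P\le V$ by \eqref{eq:mono}, and $C\cdot P\to\infty$ by Lemma~\ref{lem:fib}(1). So $\lambda$, $\chi(\cO_W)$ and $\gamma$ are $o(V)$. The claim follows, since $e(W_0)=12\chi(\cO_W)$, $q(W)\le\gamma+1$ and $h^0(2K_{W_0})\le2\lambda+1$.

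Put $t=\sqrt{V/b}$, so that $t\to\infty$, $t\le\sqrt V$ and $tb=o(V)$. On a model $W''$ that carries the nef class $Q$, write
\[
Q=Q_0-\sum m_iE_i,\qquad K_{W''}=P_W+\sum E_i .
\]
Here $Q_0$ comes from $W_0$, and the $E_i$ are the total transforms of the exceptional curves of the successive blow-ups. We have $m_i\ge0$, and $m_i\ge m_j$ if the $j$-th centre is infinitely near the $i$-th. Computing in $X$, we have $K_{W''}\cdot Q=K_{W''}\cdot P\le V$, because ramification divisors are effective. Therefore
\[
P_W\cdot Q=O(V),\qquad \sum m_i=O(V).
\]

Let $W'$ be obtained from $W_0$ by blowing up only the centres with $m_i\ge t$. There are $O(V/t)=o(V)$ of them. Computing in $W$,
\[
M^2=Q^2+\sum_{m_i<t}m_i^2=O(tV),\qquad K\cdot Q=P_W\cdot Q+\sum_{m_i\ge t}m_i .
\]
This gives (1), the estimate for $K^2$, and the first half of (3).

Take $A$ from Lemma~\ref{lem:A}, with $x=Q_0/\sqrt{Q_0^2}$ in the $K3$ case. Then $A^2$ and $A\cdot K=A\cdot P_W$ are $O(1+\vol(W))$, which gives (2). If $\kappa(W)\ge1$, then $A\cdot Q\le K\cdot Q$. In the $K3$ case
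\[
A\cdot Q\le2\sqrt{Q_0^2}=2\Bigl(M^2+\sum_{m_i\ge t}m_i^2\Bigr)^{1/2}\le O(\sqrt{tV})+2\,K\cdot Q .
\]
Classes from $W$ have the same product with $P$ as with $Q$, so (3) follows.
\end{proof}

For $g\in G\smallsetminus H$, let $D_g$ be the coincidence divisor, with respect to $W'$, of the inclusion of $W$ and $g|_W$. Fix a $G$-equivariant model $X'$ that maps to $W'$ and carries all the $D_g$. The two maps $p_1,p_2:X'\to W'$ attached to $g$ agree on $D_g$, so
\begin{equation}\label{eq:sym}
K\cdot D_g=gK\cdot D_g .
\end{equation}
By Lemmas~\ref{lem:A}(2) and \ref{lem:model}(3),
\begin{equation}\label{eq:DP}
0\le D_g\cdot P=O(A\cdot P)=O(V).
\end{equation}

\subsection{The self-intersection of the coincidence divisor}

\begin{lem}\label{lem:lef}
For $g\notin H$ we have $D_g^2+K\cdot D_g=o(V)$ and $\|D_g\|^2=O(V)$.
\end{lem}

\begin{proof}
Write $D=D_g$, and let $n=[X:W]$ be the degree of $p_1$ and of $p_2$. We compute the pull-back of the class of the diagonal of $W'$ in two ways. The excess intersection formula \cite[Proposition~6.1]{Ful} and the K\"unneth decomposition give
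\[
-K\cdot D-D^2=\sum_i(-1)^i\operatorname{tr}\bigl(p_{1*}p_2^*\mid H^i(W',\mathbb C)\bigr).
\]
We bound the trace on each Hodge component. The class $M$ is nef and big, and $p_{1*}P=p_{2*}P=nM$ because $P$ is $G$-invariant.

The traces on $H^0$ and $H^4$ equal $n$. On $H^{2,0}$ and $H^{0,2}$, each diagonal entry in an orthonormal basis has absolute value at most $n$, by the Cauchy--Schwarz inequality.

On $H^{1,1}(W',\mathbb R)$, choose an orthogonal basis with $e_0=M/\sqrt{M^2}$ and $e_j^2=-1$ for $j>0$. For $j>0$, both $p_1^*e_j$ and $p_2^*e_j$ lie in the negative definite space $P^\perp$. Hence $|p_1^*e_j\cdot p_2^*e_j|\le n$. By \eqref{eq:hodge},
\[
0\le p_1^*e_0\cdot p_2^*e_0\le2n^2M^2/V=O(t).
\]

On $H^{1,0}$, use the positive definite form $\langle\alpha,\beta\rangle=\sqrt{-1}\int\alpha\wedge\bar\beta\wedge M$. Let $\alpha$ be a unit vector, and let $\theta$ be the nef class of $\sqrt{-1}\,\alpha\wedge\bar\alpha$. Apply Cauchy--Schwarz to the semipositive form that $p_1^*M$ defines on $H^{1,0}(X')$, and then \eqref{eq:hodge}. This gives
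\[
|\langle p_{1*}p_2^*\alpha,\alpha\rangle|^2\le n\,(p_2^*\theta\cdot p_1^*M)\le2n^3M^2/V=O(t).
\]
So the trace on $H^1$ is $O(t\,b_1)$. By Poincar\'e duality, with $p_1$ and $p_2$ exchanged, the same holds on $H^3$.

The total is $O\bigl(b_2+t(1+b_1)\bigr)$, which is $o(V)$ by Lemma~\ref{lem:model}. Finally, $\|K\|^2=O(V)$ by the same lemma. Using \eqref{eq:DP} we get
\[
\|D\|^2=O(V)+K\cdot D\le O(V)+\|K\|\,\|D\|,
\]
and hence $\|D\|^2=O(V)$.
\end{proof}

\begin{lem}\label{lem:KD}
For $g\notin H$ we have $K\cdot D_g\le o(V)$.
\end{lem}

\begin{proof}
Suppose that $D=D_g$ satisfies $K\cdot D\ge c'V$ for a constant $c'>0$. Since $\|D\|^2=O(V)$, we get $\|K\|^2\asymp V$. As $K^2=o(V)$, this means that $K\cdot P\asymp V$.

We apply Proposition~\ref{prop:frob} with $K_1=K$, $K_2=gK$, $r=h^0(2K)+1$ and $B=\varepsilon P$. Here $\varepsilon>0$ is a small rational constant. By Lemma~\ref{lem:lef},
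\[
(K_1+D-B)^2+(K_2-B)^2=K\cdot D-2\varepsilon\,(2K+D)\cdot P+2\varepsilon^2V+o(V).
\]
Since $(2K+D)\cdot P=O(V)$ and $K\cdot P\asymp V$, conditions (1) and (2) hold for small $\varepsilon$.

Let $w\in U$ be very general. Split $\Sigma_w$ into $2n$ tuples of $r$ points, each of which lies over $w$ under one of the maps $p_i$. Each of these tuples is very general in $(X')^r$, and $r=o(V)$. Apply Lemma~\ref{lem:sesh} to each of them with $c=6n/\varepsilon$. Adding the resulting nef classes and multiplying by $\varepsilon/2n$ gives condition (3). Hence $h^0(2K)\ge r$, which contradicts the choice of $r$.
\end{proof}

\begin{lem}\label{lem:nonzero}
There is $g\notin H$ with $\|D_g\|^2\asymp V$.
\end{lem}

\begin{proof}
Let $\Delta=\sum_{h\in G}\sum_{g\notin H}hD_g$. It is an invariant divisor on $X'$, and it contains the coincidence divisor of any two distinct conjugate embeddings of $W$. By (b), no element $\gamma\ne1$ of $G$ acts trivially on all conjugates of $W$. So \eqref{eq:inertia} gives $v(\Delta)\ge1$ for every divisorial valuation $v$ of $X$ that is ramified over $Y$.

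Consider an invariant section of $m(K_{X'}-|G|\Delta)$. As an $m$-canonical form, it vanishes to order at least $m(e-1)$ along each divisorial valuation of ramification index $e$. It therefore descends to a regular $m$-canonical form on a model of $Y$. Consequently
\[
|G|\vol(Y)\ge\vol(K_{X'}-|G|\Delta)\ge\vol(P-|G|\Delta).
\]
If the lemma were false, we would have $\|\Delta\|^2=o(V)$. Then both $(P-|G|\Delta)^2$ and $(P-|G|\Delta)\cdot P$ would equal $V+o(V)$. By Riemann--Roch the last volume would be at least $V+o(V)$, contradicting (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Take $g$ as in Lemma~\ref{lem:nonzero}, and put $D=D_g$. By Lemmas~\ref{lem:lef} and \ref{lem:KD} we have $D^2\ge-o(V)$. Since $2(D\cdot P)^2/V=\|D\|^2+D^2$, it follows that $D\cdot P\asymp V$. By \eqref{eq:DP} and Lemma~\ref{lem:model}(3), we get $A\cdot P\asymp V$ and then $K\cdot P\asymp V$. By Lemma~\ref{lem:model}(2), the classes $A$ and $K$ are null and $A\parallel K$.

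Now $A\cdot D\ge0$, because $A$ is nef and $D$ is effective. By \eqref{eq:null} this implies $K\cdot D\ge-o(V)$. Hence $K\cdot D$ and $D^2$ are both $o(V)$. So $D$ is null, and by \eqref{eq:sym}
\[
A\parallel K\parallel D\parallel gK\parallel gA .
\]
The subgroup $G'=\{h\in G\mid hA\parallel A\}$ thus contains both $H$ and $g$.

Let $X_0$ be the compositum of the fields $hW$, $h\in G'$. Lemma~\ref{lem:comp} gives $P_{X_0}\cdot A=o(V)$, and $P_{X_0}\cdot P\le V$ by \eqref{eq:mono}. By \eqref{eq:hodge},
\[
P_{X_0}^2\le\frac{2\,(P_{X_0}\cdot A)(P_{X_0}\cdot P)}{A\cdot P}=o(V).\qedhere
\]
\end{proof}

\section{Covers and correspondences of a $K3$ surface}

We apply Proposition~\ref{prop:key} twice: first to covers of $S$, and then to a self-correspondence of least degree. An extension is called \emph{primitive} if it is non-trivial and has no proper intermediate field.

\subsection{Covers of bounded degree}

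\begin{prop}\label{prop:prim}
Let $S\subset Y\subset Z$, where $Y$ is not fibred and $Z/Y$ is primitive. Let $X$ be the Galois closure of $Z/Y$. Then $Z$ is not fibred, $\vol(Z)\to\infty$, and $\vol(X)\asymp\vol(Z)$.
\end{prop}

\begin{proof}
The non-trivial group $G=\Gal(X/Y)$ fixes the $2$-form that comes from $S$. Hence $\kappa(X)\ge1$, by Lemma~\ref{lem:K3}(2). By Lemma~\ref{lem:fib}(2), $V=\vol(X)\to\infty$ and $X$ is not fibred.

Suppose that $\vol(Z)=o(V)$. We check Set-up~\ref{setup:key} with $W=Z$. Condition (a) follows from \eqref{eq:mono}. Condition (c) holds because $P_X$ is $G$-invariant, so that $Q=P_X$. For (b), let $T$ be the function field of the base of a genus one fibration of $Z$. Then $T\not\subset Y$, since $Y$ is not fibred. So $Z=YT$ by primitivity, and the embeddings are admissible.

The subgroup $H=\Gal(X/Z)$ is maximal in $G$. So Proposition~\ref{prop:key} gives $G'=G$. But the compositum of all conjugates of $Z$ is $X$, which has volume $V$. This contradiction shows that $\vol(Z)\asymp V$.

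Finally, suppose that $Z$ has a fibration of bounded genus, with fibre class $C$. Then $P_Z\cdot C=O(1)$. By \eqref{eq:hodge} and \eqref{eq:mono},
\[
P_X\cdot C\le2\,(P_X\cdot P_Z)(C\cdot P_Z)/P_Z^2=O(1).
\]
Then $X$ is fibred by Lemma~\ref{lem:fib}(1), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Every finite extension of $S$ is a tower of primitive extensions, and $S$ is not fibred by Lemma~\ref{lem:K3}(1). By Proposition~\ref{prop:prim} and induction, no extension $Z$ of $S$ of bounded degree is fibred, and $\vol(Z)\to\infty$ unless $Z=S$. So for fixed $k$ and $h$ there is no sequence of counterexamples with $\mu(S)\to\infty$.
\end{proof}

\subsection{Self-correspondences}
By a \emph{pair of index $N$} we mean two distinct subfields $S',S''$ of some function field, both isomorphic to $S$, such that $[S'S'':S']=[S'S'':S'']=N$. Necessarily $N\ge2$.

Pairs arise as follows. Let $S'\subset X$ be a copy of $S$, and let $g$ be an automorphism of $X$ of bounded order that is not the identity on $S'$. Then $gS'\ne S'$ by Lemma~\ref{lem:K3}(3), and $[X:gS']=[X:S']$. So $S'$ and $gS'$ form a pair.

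\begin{prop}\label{prop:pair}
There is no pair of bounded index.
\end{prop}

\begin{proof}
Suppose otherwise, and choose a pair $S',S''$ whose index $N$ is the least possible constant. Put $Z=S'S''$ and $V_0=\vol(Z)$. By Theorem~\ref{thm:covers}, $V_0\to\infty$, and no extension of $S'$ or $S''$ of bounded degree is fibred.

Choose intermediate fields $S'\subset W\subset Z$ and $S''\subset Y\subset Z$, each maximal among those of volume $o(V_0)$. Both differ from $Z$, and $Z=WY=S'Y$. Exchanging the two sides if necessary, we may assume that
\begin{equation}\label{eq:wlog}
[W:S']\le[Y:S''].
\end{equation}
Let $X$ be the Galois closure of $Z/Y$, with group $G$. Put $V=\vol(X)$ and $P=P_X$.

\emph{Step 1: there are nef classes $B_W\in\cN(W)$ and $B_Y\in\cN(Y)$ with}
\begin{equation}\label{eq:close}
B_W^2\asymp B_Y^2\asymp V_0,\qquad B_W\cdot P_Z=O(V_0),\qquad B_Y\cdot P_Z=O(V_0).
\end{equation}
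Choose $W\subset Z_1\subset Z$ with $Z_1/W$ primitive, and let $X_1$ be the Galois closure of $Z_1/W$. By maximality of $W$ we have $\vol(Z_1)\asymp V_0$. So $\vol(X_1)\asymp V_0$ by Proposition~\ref{prop:prim}. The class $B_W=P_{X_1}$ is Galois invariant, so it lies in $\cN(W)$. By \eqref{eq:mono}, both $B_W\cdot P_{Z_1}$ and $P_Z\cdot P_{Z_1}$ are $O(V_0)$. Now \eqref{eq:hodge} with $z=P_{Z_1}$ gives $B_W\cdot P_Z=O(V_0)$. The same argument applies to $Y$.

\emph{Step 2: the hypotheses of Set-up~\ref{setup:key} hold.} The group $G$ fixes $B_Y$. Hence \eqref{eq:close} and \eqref{eq:hodge} with $z=B_Y$ give $gP_Z\cdot P_Z=O(V_0)$ for all $g\in G$. The surface $Z$ is of general type, and its conjugates generate $X$. Lemma~\ref{lem:comp}, applied to $Z$, therefore gives $P\cdot P_Z=O(V_0)$. By \eqref{eq:hodge} and \eqref{eq:mono} we conclude that $V\asymp V_0$. This proves (a).

Condition (b) holds because $W$ is not fibred, and so has no genus one fibration. For (c), use \eqref{eq:hodge} with $z=P_Z$ to get $Q\cdot B_W=P\cdot B_W=O(V)$. Then
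\[
Q^2\le(Q\cdot B_W)^2/B_W^2=O(V).
\]

\emph{Step 3: a pair of smaller index.} Put $H=\Gal(X/Z)$, and take $G'\supsetneq H$ as in Proposition~\ref{prop:key}. Let $X_0$ be the compositum of the fields $gW$, $g\in G'$. The field $X_0^H=X_0\cap Z$ contains $W$ and has volume $o(V)$. By maximality it equals $W$. Hence $W$ is an extension of $X_0^{G'}$ of degree at most $[G':H]\le[Z:Y]$.

Take $g\in G'\smallsetminus H$. Since $Z=S'Y$, the element $g$ is not the identity on $S'$. So $S'$ and $gS'$ form a pair. Moreover, $g$ sends a primitive element of $W/X_0^{G'}$ to a different root of its minimal polynomial. Therefore $[W\cdot gW:W]<[Z:Y]$. Using \eqref{eq:wlog}, we obtain
\[
[S'\cdot gS':S']\le[W\cdot gW:W]\,[W:S']<[Z:Y]\,[Y:S'']=N .
\]
This contradicts the minimality of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that for some $k$ there is a sequence of counterexamples with $\mu(S)\to\infty$. In terms of function fields, $Z=SY$ has bounded degree over $S$ and over $Y$, and $Z\ne Y$. Let $X$ be the Galois closure of $Z/Y$. Some $g\in\Gal(X/Y)$ is not the identity on $Z$, and hence not on $S$. Then $S$ and $gS$ form a pair of bounded index, contradicting Proposition~\ref{prop:pair}.
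\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Here $\mu(S)=2d$. If $\corrdeg(S,Y)\le k$, then Theorem~\ref{thm:main} gives a dominant map $Y\dashrightarrow S$ of degree at most $k$. By Theorem~\ref{thm:covers}, either this map is birational or $Y$ is of general type. This proves (1).

For (2), apply Theorem~\ref{thm:main} to each of the two factors. The correspondence is then the graph of a birational self-map of $S$, that is, of an automorphism. A $K3$ surface of Picard rank one and degree $2d>2$ has no non-trivial automorphism \cite[Chapter~15, \S2]{Huy}.

The last assertion follows from (1), since very general $S_1$ and $S_2$ have Picard rank one and are not isomorphic.
\end{proof}

\begin{thebibliography}{BDELU17}

\bibitem[Bai24]{Bai} C.~Bai, \emph{Hodge theory, algebraic cycles of hyper-K\"ahler manifolds}, arXiv:2407.19488, \S1.3.

\bibitem[BHPV04]{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

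\bibitem[BDELU17]{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BHT15]{BHT} A.~Bayer, B.~Hassett and Y.~Tschinkel, \emph{Mori cones of holomorphic symplectic varieties of K3 type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 941--950.

\bibitem[BM14]{BM} A.~Bayer and E.~Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. \textbf{198} (2014), 505--590.

\bibitem[BCCD26]{BCCD} D.~Bejleri, N.~Chen, B.~Church and K.~DeVleming, \emph{Irrationality and Noether--Lefschetz loci in the moduli space of K3 surfaces}, arXiv:2611.14294.

\bibitem[BFJ08]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008), 519--538.

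\bibitem[Che19]{Chen} N.~Chen, \emph{Degree of irrationality of very general abelian surfaces}, Algebra Number Theory \textbf{13} (2019), 2191--2198.

\bibitem[EL93]{EL93} L.~Ein and R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.

\bibitem[EL20]{EL20} L.~Ein and R.~Lazarsfeld, \emph{The Konno invariant of some algebraic varieties}, Eur. J. Math. \textbf{6} (2020), 420--429.

\bibitem[Ful98]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Huy16]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Iit70]{Iit} S.~Iitaka, \emph{Deformations of compact complex surfaces II}, J. Math. Soc. Japan \textbf{22} (1970), 247--261.

\bibitem[Kul99]{Kul} Vik.~S.~Kulikov, \emph{On Chisini's conjecture}, Izv. Math. \textbf{63} (1999), 1139--1170.

\bibitem[LM23a]{LM} R.~Lazarsfeld and O.~Martin, \emph{Measures of association between algebraic varieties}, Selecta Math. \textbf{29} (2023), Paper No.~46.

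\bibitem[LM23b]{LM2} R.~Lazarsfeld and O.~Martin, \emph{Measures of association between algebraic varieties, II: self-correspondences}, arXiv:2302.14198.

\bibitem[Mor23]{Mor} F.~Moretti, \emph{The polarized degree of irrationality of K3 surfaces}, arXiv:2303.07289.

\bibitem[MP26]{MP} F.~Moretti and G.~Passeri, \emph{Curves on the product of two $K$-trivial surfaces}, arXiv preprint, April 2026.

\bibitem[MS14]{MS} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem[Nor83]{Nori} M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{16} (1983), 305--344.

\bibitem[Sta17]{Sta} D.~Stapleton, \emph{The degree of irrationality of very general hypersurfaces in some homogeneous spaces}, Ph.D. thesis, Stony Brook University, 2017.

\end{thebibliography}

\end{document}
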